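\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Del}{\mathbb{D}}
\newcommand{\SSS}{\mathsf{S}}
\newcommand{\MMM}{\mathsf{M}}
\newcommand{\LLL}{\mathsf{L}}
\newcommand{\cF}{\mathscr{F}}
\newcommand{\cK}{\mathscr{K}}
\newcommand{\cN}{\mathscr{N}}
\newcommand{\cP}{\mathscr{P}}
\newcommand{\pa}{\partial}
\newcommand{\ov}{\overline}
\newcommand{\vep}{\varepsilon}
\newcommand{\vol}{\mathrm{vol}_{WP}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Res}{Res}
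\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Mob}{M\ddot{o}b}

\begin{document}

\title[Weil-Petersson measures and the SLE loop]
{Weil-Petersson measures in large genus\\ and the SLE loop}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the SLE loop is a large genus limit of random quasi-Fuchsian groups. Let $X$ be a closed hyperbolic surface, let $\SSS$ be the Liouville action (four times the renormalized volume) on its Bers slice, and let $c\leq 0$. We choose a point $Y$ of a Teichm\"uller ball according to the measure $e^{-(26-c)\SSS/24\pi}\vol$, and observe the component of the domain of discontinuity that covers $Y$ from a random base point. We prove that if $X$ converges locally to the hyperbolic plane, and afterwards the radius tends to infinity avoiding a set of bounded length, then this domain converges in law to the exterior of the SLE$_\kappa$ loop with central charge $c$. The same limit is seen on each individual $Y$, apart from an exponentially small fraction. We also prove that the Lebesgue measure in Bers coordinates, with a confining term that is removed in the limit, leads to the outer boundary of the Brownian loop.
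\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
The universal Liouville action $\SSS_1$ of Takhtajan and Teo \cite{TT} is a K\"ahler potential of the Weil-Petersson metric on the Hilbert manifold $T_0(1)$. One of the original reasons for studying this metric was the proposal, coming from string theory, to replace integrals over the Teichm\"uller spaces of all genera by one integral over the universal space \cite{BR,NV,HR}. The natural candidate for the measure is
\begin{equation}\label{formal}
\exp\Bigl(-\frac{26-c}{24\pi}\,\SSS_1\Bigr)\vol .
\end{equation}
This expression is formal: $T_0(1)$ has no volume form, and it meets the Teichm\"uller space of a closed surface only at the origin. Here we prove that for $c\leq0$ the analogous measures on finite-dimensional Teichm\"uller spaces, suitably cut off, have a local limit as the genus tends to infinity. The limit is the loop version of the Schramm-Loewner evolution SLE$_\kappa$, where
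\begin{equation}\label{ckappa}
c=\frac{(6-\kappa)(3\kappa-8)}{2\kappa},\qquad 0<\kappa\leq\frac83 .
\end{equation}

Several connections between $\SSS_1$ and SLE are known. Wang \cite{W19} identified $\SSS_1/\pi$ with the Loewner energy, and Carfagnini and Wang \cite{CW} showed that it gives the Onsager-Machlup functional of the SLE loop measure. Following the program of Airault and Malliavin \cite{AM} and of Kontsevich and Suhov \cite{KSu}, the action of the Virasoro algebra on this measure was studied in \cite{CP,GQW,BJ1}, and the quasi-invariance of its conformal welding in \cite{BJ2,FS}. These works start from SLE. On the geometric side, Bridgeman, Bromberg, Vargas Pallete and Wang \cite{BBVW} expressed $\SSS_1$ as a renormalized volume in hyperbolic $3$-space. They pointed out that no holographic description of SLE itself was known, even conjecturally; see also \cite{W26}. Our result gives such a description. Its starting data are hyperbolic $3$-manifolds, their renormalized volumes and the Weil-Petersson volume form.

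We now state the result. Let $X$ be a closed hyperbolic surface of area $|X|$ and let $T$ be its Bers slice. A point $Y\in T$ determines a quasi-Fuchsian group $\Gamma$ with components $\Omega,\Omega^*$ such that $\Omega/\Gamma=X$ and $\Omega^*/\Gamma=Y$. Denote by $d(Y)$ the Teichm\"uller distance from $Y$ to the Fuchsian point $\bar X$, by $B(r)$ the ball $\{d\leq r\}$, and by $\SSS$ the Liouville action on $T$, normalized by $\SSS(\bar X)=0$. A unit tangent vector $y$ of $Y$ determines a Riemann mapping of $\Del^*=\{|z|>1\}\cup\{\infty\}$ onto $\Omega^*$. After composition with a M\"obius transformation it takes the form
\[
g_y(z)=z+\frac{b_1}{z}+\frac{b_2}{z^2}+\dots
\]
Let $\nu_Y$ be the law of $g_y$ for uniformly distributed $y$, and let $\nu_\kappa$ be the law of the exterior Riemann mapping of the SLE$_\kappa$ loop, normalized in the same way. We consider sequences of surfaces $X$ with systole bounded below that converge to the hyperbolic plane in the sense of Benjamini and Schramm. Choose $Y$ according to
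\begin{equation}\label{gibbs}
\MMM=\exp\Bigl(-\frac{26-c}{24\pi}\,\SSS\Bigr)\vol,
\end{equation}
restricted to $B(r)$ and normalized. The main result, Theorem \ref{mainA}, says that for every weak neighbourhood $\cN$ of $\nu_\kappa$ there is $\delta>0$ such that, far enough along the sequence,
\begin{equation}
\mathrm{Prob}\,(\nu_Y\notin\cN)\leq e^{-\delta|X|}.
\end{equation}
This holds for all $r$ in an arbitrarily long interval $[1,R]$, except for a set of radii whose length is bounded independently of $R$. Theorem \ref{mainB} has no exceptional set. It gives the same conclusion for the measure
\[
\exp\Bigl(\frac{c}{24\pi}\,\SSS-\vep|X|d\Bigr)\lambda
\]
on all of $T$, where $\lambda$ is the Lebesgue measure in Bers coordinates and $\vep>0$ is any sufficiently small number. In particular, for $c=0$ the Lebesgue measure produces Werner's measure on the outer boundaries of Brownian loops.

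The scope of these theorems is as follows. The cutoff in $d$ is removed after the genus has tended to infinity. The convergence is that of the domain $\Omega^*$, in the sense of Carath\'eodory. The range $0<c\leq1$ is not covered.

The paper is organized in the following way. In Section 2 we write down Ward identities, that is, integration by parts formulas for the vector fields of Kirillov and Yuriev \cite{KY} on the space of univalent functions, and prove that they have at most one solution. In Section 3 we show that the SLE loop satisfies them. The number $26$ appears there as the trace of a finite matrix.

In Section 4 we prove that $|X|^{-1}\log\MMM(B(r))$ is asymptotically bounded, uniformly in $r$. There the number $26$ has a different source, the local index theorem for quadratic differentials. We also use the Grunsky operators to bound $\SSS$ from below. In Section 5 we construct vector fields on $T$ of bounded Teichm\"uller length whose divergence with respect to $\MMM$ is, to leading order, $|X|$ times the defect of $\nu_Y$ in a Ward identity. In Section 6 we combine these facts. A set on which a Ward identity fails is expanded exponentially by the corresponding flow, and the bound on $\MMM(B(r))$ leaves no room for such an expansion unless the set is exponentially small.

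\section{Ward identities on the space of univalent functions}
\subsection{Variations}
Let $\Sigma_0$ be the compact space of univalent functions $g(z)=z+\sum_{k\geq1}b_kz^{-k}$ on $\Del^*$. The set $E(g)=\CC\setminus g(\Del^*)$ lies in the disk $|w|\leq2$ and has area
\[
A(g)=\pi\Bigl(1-\sum_{k\geq1}k|b_k|^2\Bigr).
\]
We write the Schwarzian derivative as $\mathcal{S}(g)=\sum_{n\geq2}s_nz^{-n-2}$ and put $s_1=0$. The group $\Mob(\Del^*)$ acts on $\Sigma_0$ by precomposition followed by M\"obius normalization. A \emph{polynomial} on $\Sigma_0$ is a polynomial in finitely many of the $b_k,\bar b_k$. The density of the hyperbolic metric is denoted by $\rho$; on the unit disk $\Del$ and on $\Del^*$ it equals $4(1-|z|^2)^{-2}$.

For vector fields near $\infty$ put $g_*u=(ug')\circ g^{-1}$ and $g^*v=(v\circ g)/g'$, and let $[\,\cdot\,]_+$ denote the polynomial part of a Laurent series. For $n\geq1$ and $t\in\CC$ the field $\xi=tz^{n+1}-\bar tz^{1-n}$ is tangent to $S^1$. It defines a variation of $g\in\Sigma_0$ and of a marked point $w\in E(g)$:
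\begin{equation}\label{variation}
\delta g=v\circ g-g'\xi,\qquad\delta w=v(w),\qquad v=[g_*\xi]_+=tv_n-\bar t\delta_{n1},
\end{equation}
where $v_n=[g_*z^{n+1}]_+$. Note that $\delta g=O(1/z)$. For a polynomial $Q$ in the variables $w,b_k$ and their conjugates write
\[
\delta Q=tD_nQ+\bar t\bar D_nQ.
\]
The operators $D_1,\bar D_1$, together with rotations, generate the action of $\Mob(\Del^*)$. If $P_1,P_2$ are holomorphic polynomials, then
\begin{equation}\label{split}
D_n(P_1\bar P_2)=(L_{-n}P_1)\bar P_2+P_1\ov{L_nP_2},
\end{equation}
where the derivations $L_{\pm n}$ are given by
\begin{alignat*}{2}
L_{-n}g&=v_n\circ g-z^{n+1}g',&\qquad L_{-n}w&=v_n(w),\\
L_ng&=z^{1-n}g'-\delta_{n1},&\qquad L_nw&=-\delta_{n1}.
\end{alignat*}
Give $w$ weight $1$ and $b_k$ weight $k+1$; these are the weights of the rotation action. Then $s_n$ and $v_n'(w)$ have weight $n$, the derivation $L_{-n}$ raises the weight by $n$, and $L_n$ lowers it by $n$.

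The function
\[
H(z,\zeta)=\frac{g'(\zeta)^2}{g'(z)(g(\zeta)-g(z))}-\frac1{\zeta-z}
=\sum_{j\geq1,\,k\geq0}N_{jk}z^{-j}\zeta^{-k-1}
\]
is holomorphic on $\Del^*\times\Del^*$. It does not change when $g$ is post-composed with an affine map. The coefficients of $g'(\zeta)^2/(g(\zeta)-w)$ at $\zeta=\infty$ are polynomials in $w$, so that
\begin{equation}\label{faber}
g^*[g_*z^k]_+=z^k+\sum_{j\geq1}N_{jk}z^{-j},\qquad k\geq0.
\end{equation}

\begin{lemma}\label{anomaly}
For $n\geq1$,
\[
\sum_{j+k=n}(n+1+j)N_{jk}=-\frac{13}{6}s_n.
\]
\end{lemma}
\begin{proof}
Since $n+1+j=2j+(k+1)$, the sum is the coefficient of $z^{-n-2}$ in $-(2\pa_z+\pa_\zeta)H|_{\zeta=z}$. Put $p=g''/g'$ and $q=g'''/g'$. Taylor's formula gives
\[
H(z,z+h)=\tfrac32p+\bigl(\tfrac14p^2+\tfrac56q\bigr)h+O(h^2).
\]
Therefore on the diagonal
\[
(2\pa_z+\pa_\zeta)H=3(q-p^2)-\tfrac14p^2-\tfrac56q=\tfrac{13}{6}\mathcal{S}(g).\qedhere
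\]
\end{proof}

We also need general harmonic Beltrami differentials $\mu=\bar\psi/\rho$, where $\psi$ is a holomorphic quadratic differential on $\Del^*$ and $\psi/\rho$ is bounded. Let $F^t$ be the quasiconformal self-map of $\Del^*$ with dilatation $t\mu$, normalized as follows: after the change of coordinate $z\mapsto1/z$, which turns $\Del^*$ into $\Del$, we require $F^t(0)=0$ and $F^t_z(0)>0$. In this coordinate let $\Psi'''=\psi$ and $\Psi=O(z^3)$. Then at $t=0$,
\begin{equation}\label{ahlfors}
\pa_tF=\tfrac14\bigl((1-|z|^2)^2\ov{\Psi''}+2z(1-|z|^2)\ov{\Psi'}+2z^2\ov{\Psi}\bigr),\qquad
\pa_{\bar t}F=-\tfrac12\Psi
\end{equation}
(cf.~\cite{Ahl}). Indeed, the field $t\pa_tF+\bar t\pa_{\bar t}F$ has $\bar\pa$-derivative $t\mu$, is tangent to $S^1$, and vanishes at $0$ together with its $z$-derivative.

Suppose that $g\in\Sigma_0$ has a quasiconformal extension. Define $g^t\in\Sigma_0$ by $g^t\circ F^t=w^t\circ g$, where $w^t$ is a quasiconformal map of the plane that is conformal inside $E(g)$. Write the first variation of a polynomial $P$ as $tD_\mu P+\bar t\bar D_\mu P$. For $n\geq2$ put
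\[
\psi_n=-2(n^3-n)z^{-n-2},\qquad\mu_n=\bar\psi_n/\rho .
\]
By \eqref{ahlfors}, the velocity of $F^t$ on $S^1$ for $\mu=\mu_n$ is $\xi$. The function $(\delta g+g'\xi)\circ g^{-1}$ outside $E(g)$ and the velocity of $w^t$ inside it join to form an entire function, which must be $v$. Together with a direct integration this gives
\begin{equation}\label{mun}
D_{\mu_n}=D_n,\qquad\iint_{\Del^*}\mu_nz^{-m-2}d^2z=-\pi\delta_{nm},\qquad n,m\geq2.
\end{equation}

\begin{lemma}\label{bound}
For every polynomial $P$ there is a constant $C_P$ such that
\[
|D_\mu P|+|\bar D_\mu P|\leq C_P\iint_{\Del^*}|\mu|\,\frac{1+|g'(\zeta)|^2}{|\zeta|^4}\,d^2\zeta .
\]
The right-hand side is at most $C_P'\|\mu\|_\infty$, with $C'_P$ independent of $g$.
\end{lemma}
\begin{proof}
It suffices to treat $P=b_k$. By \eqref{ahlfors}, the boundary velocity of $F^t$ has no component along the M\"obius fields. The Ahlfors-Bers variational formula then shows that $D_\mu b_k$ and $\ov{\bar D_\mu b_k}$ are pairings of $\mu$ with integrable holomorphic quadratic differentials on $\Del^*$. Their Laurent coefficients are found from \eqref{mun}.

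The second differential is a Laurent polynomial with bounded coefficients, since $L_nb_k=0$ for $n>k+1$. By \eqref{faber}, the first one is the coefficient of $z^{-k}$ in $-\pi^{-1}g'(z)H(z,\zeta)$, with the terms $\zeta^{-1},\zeta^{-2},\zeta^{-3}$ removed. This coefficient has the form $g'(\zeta)^2p_1(g(\zeta))+p_2(\zeta)$, where the polynomials $p_1,p_2$ are bounded uniformly on $\Sigma_0$. This gives the required bound for the kernel when $|\zeta|\leq2$, and the maximum principle gives it when $|\zeta|\geq2$. The last assertion holds because $g(\{1<|\zeta|<2\})$ has bounded area.
\end{proof}

\subsection{Uniqueness}
From now on $c\leq0$ is fixed, and we put
\[
a=\frac{26-c}{12}.
\]
\begin{definition}
A finite, rotation invariant measure $m$ on $\Sigma_0$ satisfies the \emph{Ward identities} if for all polynomials $P$ and all $n\geq1$,
\begin{equation}\label{ward}
\int(D_nP+as_nP)\,dm=0.
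\end{equation}
A finite, rotation invariant measure $\hat m$ on $\Sigma_0\times\{|w|\leq2\}$ satisfies the \emph{marked Ward identities} if for all polynomials $Q$ and all $n\geq1$,
\begin{equation}\label{marked}
\int\bigl(D_nQ+v_n'(w)Q+as_nQ\bigr)\,d\hat m=0.
\end{equation}
\end{definition}
For a $\Mob(\Del^*)$-invariant measure, \eqref{ward} holds automatically when $n=1$.

\begin{proposition}\label{unique}
Each of the systems \eqref{ward} and \eqref{marked} has at most one non-zero solution, up to a constant factor.
\end{proposition}
\begin{proof}
Let $\hat m$ be a probability measure satisfying \eqref{marked}. Denote by $\cP_N$ the finite-dimensional space of holomorphic polynomials of weight $N$, and put $(P_1,P_2)=\int P_1\bar P_2\,d\hat m$. Different weights are orthogonal by rotation invariance. Put $\ell_{-n}=L_{-n}+v_n'(w)+as_n$. By \eqref{split},
\begin{equation}\label{adjoint}
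(\ell_{-n}P_1,P_2)=-(P_1,L_nP_2).
\end{equation}

A polynomial $P\in\cP_N$ with $N\geq1$ that is annihilated by all $L_n$, $n\geq1$, is zero. Indeed, let $n$ be the largest weight of a variable occurring in $P$. Then $L_nP=\pa P/\pa b_{n-1}$ if $n\geq2$, and $L_1P=-\pa P/\pa w$ if $n=1$.

We show by induction on $N$ that the form on $\cP_N$ is positive-definite and independent of $\hat m$. This is clear for $N=0$. Let $N\geq1$, and let $P\in\cP_N$ be orthogonal to $\sum_n\ell_{-n}\cP_{N-n}$. By \eqref{adjoint} and the induction hypothesis, $L_nP=0$ for all $n$, so that $P=0$. This shows both that the form on $\cP_N$ is definite and that $\cP_N=\sum_n\ell_{-n}\cP_{N-n}$. Hence \eqref{adjoint} determines the form on $\cP_N$.

Thus all moments of $\hat m$ are determined, and they determine a measure on a compact space. For \eqref{ward} the proof is the same, with the variable $w$ and the term $v_n'$ omitted.
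\end{proof}

\begin{remark}
Determining moments recursively from the action of the Virasoro algebra is an idea of Chavez and Pickrell \cite{CP}. It underlies the uniqueness theorem of Baverez and Jego \cite{BJ1}.
\end{remark}

For a measure $m$ on $\Sigma_0$ with $\int A\,dm<\infty$, put
\[
d\hat m=\mathbf{1}_{E(g)}(w)\,d^2w\,dm(g).
\]
\begin{lemma}\label{marking}
If $m$ satisfies \eqref{ward}, then $\hat m$ satisfies \eqref{marked}.
\end{lemma}
\begin{proof}
For $r>1$ let $E_r$ be the region bounded by $g(\{|z|=r\})$, and put $\Phi_r(g)=\iint_{E_r}Q\,d^2w$. By Stokes' theorem, $\Phi_r$ is a contour integral over $|z|=r$ of a polynomial in $g,\bar g,g'$ and finitely many coefficients. Truncating the Laurent series of $g$ approximates $\Phi_r$ and $D_n\Phi_r$ uniformly on $\Sigma_0$. Hence \eqref{ward} holds for $\Phi_r$.

By \eqref{variation}, the boundary of $E_r$ moves with velocity $v-g_*\xi$. The field $v$ contributes $\iint_{E_r}(D_nQ+v_n'Q)\,d^2w$ to $D_n\Phi_r$. The normal component of $\xi$ on $|z|=r$ is $O(r-1)$, so that for $r\leq2$ the flux of $Qg_*\xi$ is at most
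\[
C(r-1)\Bigl(1+\sum_kk^2|b_k|^2r^{-2k}\Bigr).
\]
Since $\sum k|b_k|^2\leq1$, this is uniformly bounded and tends to zero as $r\to1$. The lemma follows by dominated convergence.
\end{proof}

\section{The SLE loop measure}
\subsection{Known properties}
Let $\kappa$ be given by \eqref{ckappa}. Denote by $\LLL_\kappa$ the SLE$_\kappa$ loop measure of Zhan \cite{Zhan}; for $\kappa=8/3$ it is the measure of Werner \cite{Werner}. The exterior Riemann mapping of a Jordan curve $\gamma\subset\CC$ can be written uniquely as
\[
G=b+Rg,\qquad b\in\CC,\quad R>0,\quad g\in\Sigma_0.
\]
For a polynomial $v$, let $\Res_v(\gamma)$ be the coefficient of $z^{-1}$ in $\mathcal{S}(G)\,G^*v$. We use the following facts.
\begin{itemize}
\item[\textbf{L1.}] $\LLL_\kappa$ is a non-zero, M\"obius invariant, $\sigma$-finite measure on Jordan curves of zero area \cite{Zhan}.
\item[\textbf{L2.}] The set of loops that surround $0$ and have $1\leq R\leq2$ has finite measure. This is the finiteness of the loop shape measure; see \cite{AHS,ACSW,BJ1}. For $\kappa=8/3$, the set of all loops of diameter at least $1$ in a bounded region has finite measure \cite{Werner}.
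\item[\textbf{L3.}] Let $\phi_t$ be the local flow of a polynomial vector field $v$, and let $U$ be a disk. For small real $t$ the measure $\phi_t^*\LLL_\kappa$, restricted to loops in $U$, has the density
\begin{equation}\label{restriction}
\exp\Bigl(-\frac c6\int_0^t\re\Res_v(\phi_\tau\gamma)\,d\tau\Bigr)
\end{equation}
with respect to $\LLL_\kappa$.
\end{itemize}

Property \textbf{L3} is the infinitesimal form of conformal restriction \cite{GQW,BJ1}. To fix the constant, we recall how it arises. By \cite{Zhan}, the logarithm of the density is proportional to the change in the normalized mass of Brownian loops that meet both $\gamma$ and $\pa U$. For analytic $\gamma$ it equals $\frac{c}{24\pi}(\SSS_1(\phi_t\gamma)-\SSS_1(\gamma))$; see \cite{W21,CW}. By \cite[Corollary 4.9]{TT}, the derivative of $\SSS_1$ along $v$ is $-4\pi\re\Res_v$. Both the loop mass and \eqref{restriction} pass to the limit when a general curve is approximated by its exterior equipotentials.

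By the invariance under translations and dilations,
\begin{equation}
d\LLL_\kappa=R^{-3}\,dR\,d^2b\;d\tilde\nu_\kappa(g),
\end{equation}
where $\tilde\nu_\kappa$ is a rotation invariant measure on $\Sigma_0$, carried by the set $\{A>0\}$. Property \textbf{L2} says that $\int A\,d\tilde\nu_\kappa<\infty$, and that $\tilde\nu_{8/3}$ is finite. We shall see in Theorem \ref{mainA} that $\tilde\nu_\kappa$ is finite for all $\kappa\leq8/3$. We denote its normalization by $\nu_\kappa$.

\subsection{Characterization by the Ward identities}
\begin{proposition}\label{sleward}
The marked measure associated with $\tilde\nu_\kappa$ satisfies \eqref{marked}. If $\tilde\nu_\kappa$ is finite, then it satisfies \eqref{ward}.
\end{proposition}
\begin{proof}
Let $v$ be a polynomial, and write $G^*v=\sum_ku_kz^k$. When the curve is moved by the field $tv$, $t\in\CC$, the classical variation of the Riemann mapping is
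\[
\delta G=G'\Bigl(tG^*v-\sum_{k\geq2}\bigl(tu_kz^k-\bar t\bar u_kz^{2-k}\bigr)-i\im(tu_1)z\Bigr).
\]
Let $\pa_v$ denote the $\pa_t$-derivative at $t=0$. It is complex-linear in $v$, and
\begin{equation}\label{eta}
\pa_vG=G'\eta,\qquad\eta=\tfrac12u_1z+\sum_{k\leq0}u_kz^k .
\end{equation}

Consider test functions $f=\chi(b,R)\Phi(g)$, where $\chi$ is smooth with compact support and $\Phi(g)=\iint_{E(g)}Q\,d^2w$. If $\tilde\nu_\kappa$ is finite, we also allow $\Phi$ to be a polynomial. In the first case $f$ and its derivatives along the flows are $O(A)$, and in the second case they are bounded. So in both cases we may differentiate \textbf{L3} under the integral, which gives
\begin{equation}\label{ibp}
\int\Bigl(\pa_vf-\frac{c}{12}\Res_v\cdot f\Bigr)d\LLL_\kappa=0 .
\end{equation}

Fix $n\geq1$ and write $V=[G_*z^{n+1}]_+=\sum_{k=0}^{n+1}c_k(G)w^k$. Apply \eqref{ibp} with $v=w^k$ to the function $c_kf$, and sum over $k$. Since $G^*V=z^{n+1}+O(1/z)$, we have $\Res_V=s_n$, and comparison with \eqref{variation} gives
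\[
\sum_kc_k\pa_{w^k}=D_n+\delta_{n1}R\,\pa_{\bar b}.
\]
The last term integrates to zero. Hence
\begin{equation}\label{almost}
\int\Bigl(D_nf+\Bigl(\tau-\frac c{12}s_n\Bigr)f\Bigr)d\LLL_\kappa=0,\qquad\tau=\sum_k\pa_{w^k}c_k .
\end{equation}

Here $\tau$ is the trace of the linear map $v\mapsto\pa_vV$ on polynomials of degree at most $n+1$. We compute it in the basis $[G_*z^k]_+$. By \eqref{eta},
\[
\pa_vV=-\bigl[G_*\bigl(\eta\,(z^{n+1})'-\eta'z^{n+1}\bigr)\bigr]_+ .
\]
For $v=[G_*z^k]_+$, formula \eqref{faber} gives $\eta=\sum_jN_{jk}z^{-j}+\delta_{k0}+\frac12\delta_{k1}z$. The last two terms do not contribute to the diagonal, and the term $z^{-j}$ produces $(n+1+j)z^{n-j}$. By Lemma \ref{anomaly},
\[
\tau=-\sum_{j+k=n}(n+1+j)N_{jk}=\frac{13}{6}s_n .
\]
Thus $\tau-\frac c{12}s_n=as_n$. Integrating out $b$ and $R$ in \eqref{almost}, we obtain $\int(D_n\Phi+as_n\Phi)\,d\tilde\nu_\kappa=0$. For polynomial $\Phi$ this is \eqref{ward}. For $\Phi=\iint_EQ$ the set $E(g)$ is transported by the field $v$ of \eqref{variation}, so that $D_n\Phi=\iint_E(D_nQ+v_n'Q)$, and we get \eqref{marked}.
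\end{proof}

\begin{corollary}\label{identify}
Let $m$ be a probability measure satisfying \eqref{ward}. If $c<0$, assume in addition that $A>0$ almost surely. Then $\tilde\nu_\kappa$ is finite and $m=\nu_\kappa$.
\end{corollary}
\begin{proof}
For $c=0$ this follows from \textbf{L2} and Propositions \ref{sleward} and \ref{unique}. Let $c<0$. By Lemma \ref{marking} and Proposition \ref{sleward}, the marked measures of $m$ and $\tilde\nu_\kappa$ are non-zero solutions of \eqref{marked}, so they are proportional. Hence $A\,m$ and $A\,\tilde\nu_\kappa$ are proportional, and we may divide by $A$.
\end{proof}

\section{The Liouville action on the Bers slice}
\subsection{Sequences of surfaces}
\begin{definition}
A sequence $X_j$ of closed hyperbolic surfaces is \emph{admissible} if their systoles are bounded below by some $s>0$ and if, for every $\ell$, the fraction of the area of $X_j$ on which the injectivity radius is less than $\ell$ tends to zero.
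\end{definition}
Every sequence with systole tending to infinity is admissible, and $|X_j|\to\infty$ for every admissible sequence. We fix such a sequence and usually omit the index $j$. The symbol $o(\,\cdot\,)$ refers to $j\to\infty$ and is uniform in $Y\in B(r)$ for each fixed $r$.

We use the notation of the Introduction, with $d$ equal to half the logarithm of the extremal dilatation. The Weil-Petersson metric is given by $\iint_Y|\mu|^2\rho$ on harmonic Beltrami differentials. Let $\cF_Y$ be the unit tangent bundle of $Y$, with the invariant measure $dy$ of total mass $|X|$. A frame $y\in\cF_Y$ determines a covering $\Del^*\to Y$, which we use to lift differentials. The measure $\nu_Y$ is the image of $dy/|X|$ under $y\mapsto g_y$. It is $\Mob(\Del^*)$-invariant.

The Schwarzian derivatives $\mathcal{S}(g_y)$ are the lifts of one holomorphic quadratic differential $\vartheta$ on $Y$. The Liouville action is the real function on $T$ determined by
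\begin{equation}\label{dS}
\SSS(\bar X)=0,\qquad d\SSS(\mu)=4\re\iint_Y\vartheta\mu .
\end{equation}
It equals four times the renormalized volume of the quasi-Fuchsian manifold; see \cite{McM,TT03,KS}. By Nehari's bound $|\vartheta|\leq\frac32\rho$, we have
\begin{equation}\label{upperS}
\SSS(Y)\leq6|X|\,d(Y).
\end{equation}

Let $Y\in B(r)$. The Douady-Earle extension gives a bi-Lipschitz map $\bar X\to Y$ whose constant depends only on $r$. Hence the systole of $Y$ is at least $s'=s'(r,s)>0$, and the second condition of admissibility holds uniformly for such $Y$. Moreover, the functions $g_y$ have uniformly quasiconformal extensions, so that
\begin{equation}\label{thin}
\iint_{1<|z|<1+\eta}|g_y'|^2d^2z\to0\quad\text{as }\eta\to0,
\end{equation}
uniformly in $j$, $Y$ and $y$.

A family of functions on the bundles $\cF_Y$, $Y\in B(r)$, is called \emph{negligible} if it is uniformly bounded and tends to zero uniformly as the injectivity radius at $y$ tends to infinity. The integral of a negligible function over $\cF_Y$ is $o(|X|)$.

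\subsection{A lower bound for the action}
\begin{lemma}\label{lowerS}
For every $Y\in T$,
\[
\SSS(Y)\geq3|X|\int\log\frac{\pi}{A}\,d\nu_Y\geq0 .
\]
\end{lemma}
\begin{proof}
We repeat the computation of \cite[Theorem 4.1]{TT} with the von Neumann trace. Let $K_1,\dots,K_4$ be the Grunsky operators of \cite[Section 3.1]{TT} for the pair of Riemann mappings $\Del\to\Omega$ and $\Del^*\to\Omega^*$. They form a unitary block matrix, $K_2$ is invertible, and they intertwine the actions of the Fuchsian groups of $X$ and $Y$. For an equivariant operator on a Bergman space, let $\Tr_\Gamma$ be the integral of its kernel over the diagonal of a fundamental domain. This is a finite trace, and it is cyclic for equivariant operators between different spaces \cite{At}. Put
\begin{align*}
\mathcal{D}&=\Tr_\Gamma\log(I-K_1K_1^*)=\Tr_\Gamma\log K_2K_2^*\\
&=\Tr_\Gamma\log K_2^*K_2=\Tr_\Gamma\log(I-K_4^*K_4).
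\end{align*}

The operator $K_1$ acts between fixed spaces and is holomorphic in $Y$, and its derivative along $\mu$ is $K_2\mu K_3$ \cite[Lemma 3.7 and Theorem B.1]{TT}. Using $K_3K_1^*=-K_4K_2^*$, we get
\[
\pa\mathcal{D}(\mu)=\Tr_\Gamma\bigl((K_2K_2^*)^{-1}K_2\,\mu\,K_4K_2^*\bigr)
=\iint_Y\mu(u)K_4(u,u)\,d^2u=-\frac1{6\pi}\iint_Y\vartheta\mu .
\]
Thus $\SSS=-12\pi\mathcal{D}$.

Let $e_y$ be the normalized reproducing kernel at the base point of $y$. The Bergman density is $\rho/4\pi$, so that
\[
\mathcal{D}=\frac1{4\pi}\int_{\cF_Y}\langle\log(I-K_4^*K_4)e_y,e_y\rangle\,dy .
\]
Since $\|K_4e_y\|^2=\sum k|b_k(g_y)|^2$, Jensen's inequality bounds the integrand above by $\log(A(g_y)/\pi)$.
\end{proof}

\subsection{Lebesgue measure and Weil-Petersson volume}
The Bers embedding identifies $T$ with a bounded domain in the space of holomorphic quadratic differentials on $X$. Let $\lambda$ be the Lebesgue measure on this domain, normalized to agree with $\vol$ at $\bar X$. Put
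\[
Z_\Gamma=\prod_{\{\gamma\}}\prod_{k\geq2}(1-q_\gamma^k),
\]
where $\{\gamma\}$ runs over the primitive conjugacy classes of $\Gamma$ and $q_\gamma$, $|q_\gamma|<1$, is the multiplier. Let $Z_X$ and $Z_Y$ be the same products for the Fuchsian groups of $X$ and $Y$; they are the values of the Selberg zeta functions at $2$. The differential of the Bers embedding is the Bers integral operator on quadratic differentials. Therefore the factorization theorem of McIntyre and Teo \cite{MT} reads, in our normalization,
\begin{equation}\label{MT}
J:=\frac{d\lambda}{d\vol}=\frac{Z_XZ_Y}{|Z_\Gamma|^2}\exp\Bigl(-\frac{13}{12\pi}\SSS\Bigr).
\end{equation}

\begin{remark}
Since sign conventions for the action vary, we recall the reason for \eqref{MT}. Let $X$ vary as well. Locally $J=|h|^2\det N_X\det N_Y$, where $h$ is holomorphic and $N_X,N_Y$ are the Gram matrices of holomorphic bases of quadratic differentials. By the local index theorem \cite{ZT}, the Levi form of $\log(Z_Y/\det N_Y)$ is $13/12\pi$ times the Weil-Petersson metric, and likewise for $X$. The function $\SSS$ is a potential of this metric on quasi-Fuchsian space \cite{TT03}. So the logarithm of the ratio of the two sides of \eqref{MT} is pluriharmonic. It is invariant under the antiholomorphic involution $(X,Y)\mapsto(\bar Y,\bar X)$ and vanishes on its fixed set, the Fuchsian locus. Hence it is zero.
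\end{remark}

\begin{lemma}\label{density}
On $B(r)$ the measure \eqref{gibbs} satisfies
\[
\MMM=\exp\Bigl(\frac{c}{24\pi}\SSS+o(|X|)\Bigr)\lambda .
\]
\end{lemma}
\begin{proof}
By \eqref{MT} we have to show that $\log|Z_\Gamma|$, $\log Z_X$ and $\log Z_Y$ are $o(|X|)$. The argument for $\Gamma$ also applies to the two Fuchsian groups. Quasiconformal conjugacy gives $|q_\gamma|\leq\exp(-se^{-2r})$, so it suffices to prove that $\sum_{\{\gamma\}}|q_\gamma|^2=o(|X|)$.

With $\rho$ now the hyperbolic density of $\Omega^*$, consider the M\"obius invariant kernel
\[
k(p,p')=\frac{1}{\rho(p)\rho(p')|p-p'|^4},\qquad\text{and put}\qquad h(p)=\sum_{\gamma\neq1}k(p,\gamma p).
\]
Take a frame $y$ at $p$ and use the normalization $g_y$, in which $p=\infty$. Then $k(p,\gamma p)=1/4\rho(\gamma p)$. By the Koebe distortion theorem, this is at most a constant times the Euclidean area of the hyperbolic disk of radius $s'/4$ about $\gamma p$. These disks are disjoint and lie in $g_y(\{1<|z|\leq\coth(\iota/2)\})$, where $\iota$ is the injectivity radius of $Y$ at $p$. By \eqref{thin}, the function $h$ is negligible.

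On the other hand, let $\gamma$ be primitive and normalize it as $\gamma(w)=q_\gamma w$. In a uniform quasidisk, $\rho(p)|p|^2$ is bounded on the unit neighbourhood of the hyperbolic geodesic from $0$ to $\infty$. In this neighbourhood, therefore,
\[
k(p,\gamma p)=\frac{|q_\gamma|^2}{\rho(p)^2|p|^4|1-q_\gamma|^4}\geq C(r)^{-1}|q_\gamma|^2 .
\]
The quotient of the neighbourhood by $\gamma$ has hyperbolic area at least $2s'$. Unfolding the integral of $h$ over $Y$, we get $\sum_{\{\gamma\}}|q_\gamma|^2\leq C(r,s)\iint_Yh\rho=o(|X|)$.
\end{proof}

\begin{proposition}\label{partition}
There is a constant $C_0$, depending only on $c$ and $s$, such that
\begin{equation}\label{lebesgue}
\lambda(T)\leq e^{(C_0-1)|X|},\qquad\int_{B(1)}e^{c\SSS/24\pi}d\lambda\geq e^{-(C_0-1)|X|}.
\end{equation}
Consequently, for every $R\geq1$ and all sufficiently large $j$,
\begin{equation}\label{free}
e^{-C_0|X|}\leq\MMM(B(1))\leq\MMM(B(R))\leq e^{C_0|X|}.
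\end{equation}
\end{proposition}
\begin{proof}
The complex dimension of $T$ is $N=3|X|/4\pi$. The measure $\lambda$ is $4^N$ times the Lebesgue measure of the norm $\|\varphi\|_2^2=\iint_X|\varphi|^2\rho^{-1}$. By Nehari's bound, $T$ lies in the ball $\|\varphi\|_2^2\leq9|X|/4$. Hence $\lambda(T)\leq(9\pi|X|)^N/N!\leq e^{C|X|}$.

Put $\|\varphi\|_\infty=\sup|\varphi|/\rho$. By the Ahlfors-Weill theorem, $B(1)$ contains the set $\{\|\varphi\|_\infty\leq1/4\}$. The function $|\varphi|/\rho$ is Lipschitz with constant $C\|\varphi\|_\infty$. So there is a set of at most $C(s)|X|$ points of $X$ on which its maximum is at least $\|\varphi\|_\infty/2$, for every $\varphi$.

Let $\varphi$ be a standard complex Gaussian vector for the norm $\|\cdot\|_2$. The real and imaginary parts of $\varphi/\rho$ at the chosen points, in any frames, are centered and jointly Gaussian. Their variances are bounded in terms of $s$, by the mean value inequality. By \v{S}id\'ak's inequality \cite{Sid}, the probability that all of them are at most $1/16$ in modulus is at least the product of the individual probabilities, and hence at least $e^{-C(s)|X|}$. On this event $\|\varphi\|_\infty\leq1/4$. The Gaussian density is at most $1$, so that $\lambda(B(1))\geq e^{-C(s)|X|}$.

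Together with \eqref{upperS} this proves \eqref{lebesgue}. The bounds \eqref{free} follow from Lemma \ref{density}, because $c\leq0$ and $\SSS\geq0$.
\end{proof}

\section{Vector fields given by Poincar\'e series}
For $y\in\cF_Y$ let $\Theta_y$ denote the Poincar\'e series associated with the covering $\Del^*\to Y$ given by $y$. Fix $n\geq2$ and a polynomial $P$ on $\Sigma_0$, and define
\begin{equation}\label{field}
W(Y)=\int_{\cF_Y}P(g_y)\,\Theta_y\mu_n\,dy .
\end{equation}
This is a harmonic Beltrami differential on $Y$, and we regard $W$ as a smooth real vector field on $T$.

\begin{lemma}\label{speed}
The norm $\|W(Y)\|_\infty$ is bounded by a constant depending only on $P$ and $n$. For every polynomial $\Lambda$, the derivative of $\int\Lambda\,d\nu_Y$ along $W$ is bounded by a constant depending only on $\Lambda$, $P$ and $n$.
\end{lemma}
\begin{proof}
Unfolding \eqref{field} gives $\|W\|_\infty\leq\max|P|\iint_{\Del^*}|\psi_n|$.

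Let $F^t:Y\to Y_t$ be the quasiconformal map with dilatation $t\mu$, where $\mu$ is harmonic. It is a diffeomorphism, and the complex-linear part of its differential defines a map $y\mapsto y_t$ of unit tangent bundles. By Ahlfors' lemma \cite{Ahl}, $F^t$ preserves hyperbolic area to first order in $t$. Hence $y\mapsto y_t$ preserves $dy$ to first order. The lift of $F^t$ by the coverings attached to $y$ and $y_t$ is normalized as in Section 2.1. So the first variation of $\Lambda(g_{y_t})$ is $tD_\mu\Lambda+\bar t\bar D_\mu\Lambda$, and Lemma \ref{bound} applies.
\end{proof}

\begin{theorem}\label{divergence}
On $B(r)$ the divergence of $W$ with respect to $\MMM$ is
\[
\dv_\MMM W=2|X|\,\re\int(D_nP+as_nP)\,d\nu_Y+o(|X|).
\]
\end{theorem}
\begin{proof}
By \eqref{dS} and \eqref{mun},
\[
d\SSS(W)=4\re\int_{\cF_Y}P(g_y)\iint_{\Del^*}\mathcal{S}(g_y)\mu_n\,d^2z\,dy=-4\pi|X|\,\re\int s_nP\,d\nu_Y .
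\]
So the density in \eqref{gibbs} contributes exactly the term with $as_nP$. It remains to compute the divergence with respect to $\vol$.

Let $e_k=\bar\varphi_k/\rho$ be an orthonormal basis of harmonic Beltrami differentials on $Y$. Use the holomorphic coordinates $t\mapsto Y_t$ given by the maps $F^t$ with dilatation $\sum t_ke_k$, and let $e_k(t)$ be a Beltrami differential on $Y_t$ representing $\pa/\pa t_k$. Since the Weil-Petersson metric is K\"ahler,
\[
\dv_{\vol}W=2\re\sum_k\pa_{t_k}\big|_{t=0}\langle W(Y_t),e_k(t)\rangle_{WP}.
\]
Unfolding \eqref{field} and transporting the frames as in the proof of Lemma \ref{speed}, we have
\[
\langle W(Y_t),e_k(t)\rangle_{WP}=\int_{\cF_Y}P(g_{y_t})\,\ov{m_k(t,y)}\,dy+O(|t|^2),
\]
where $m_k(t,y)$ is the pairing of $\psi_n$ with the lift of $e_k(t)$ in the frame $y_t$. Therefore
\begin{equation}\label{twoterms}
\dv_{\vol}W=2\re\int_{\cF_Y}\Bigl(\sum_k\ov{m_k(0,y)}\,D_{e_k}P+P\,\ov{I(y)}\Bigr)dy,
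\end{equation}
where $I(y)=\sum_k\pa_{\bar t_k}m_k(0,y)$.

Consider the first term. We have $\ov{m_k(0,y)}=\langle\Theta_y\mu_n,e_k\rangle_{WP}$, so the sum over $k$ equals $D_\mu P$ with $\mu=\Theta_y\mu_n$, lifted in the frame $y$. The function $|\mu_n|$ is $O(e^{-2\sigma})$, where $\sigma$ is the hyperbolic distance to $\infty$. Hence $\mu-\mu_n$ is bounded in terms of $s'$, and it tends to zero locally uniformly on $\Del^*$ as the injectivity radius at $y$ tends to infinity. By Lemma \ref{bound}, \eqref{thin} and \eqref{mun}, the difference $D_\mu P-D_nP$ is negligible.

It remains to show that $I$ is negligible. Pass to the coordinate $1/z$, in which $\psi_n=Cz^{n-2}$ on $\Del$. The transformation rule for Beltrami differentials and a change of variables give
\[
m_k(t,y)=C\iint_{\Del}(F^t)^{n-2}(F^t_z)^2e_k\,d^2z .
\]
The map $t\mapsto F^t_z\in L^2(\Del)$ is real-analytic near $t=0$, so we may differentiate under the integral. Let $\Psi_k'''=\varphi_k$ and $\Psi_k=O(z^3)$. By \eqref{ahlfors},
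\begin{equation}\label{Iy}
I(y)=-\frac C2\iint_\Del\sum_k\bigl((n-2)z^{n-3}\Psi_k+2z^{n-2}\Psi_k'\bigr)\frac{\bar\varphi_k}{\rho}\,d^2z .
\end{equation}
The integrand is obtained by integration in $w$ from the Bergman kernel
\[
\sum_k\varphi_k(w)\ov{\varphi_k(z)}=\frac{12}{\pi}\sum_{\gamma}\frac{\gamma'(w)^2}{(1-\gamma(w)\bar z)^4},
\]
where $\gamma$ runs over the Fuchsian group of $Y$. This kernel is bounded by $C(s')\rho(w)\rho(z)$. Integrating in $w$, we see that the integrand in \eqref{Iy} is bounded by a constant times $\log(2/(1-|z|))$.

As the injectivity radius at $y$ tends to infinity, the kernel converges locally uniformly to its term with $\gamma=1$. For that term the integrand in \eqref{Iy} is $z^n$ times a function of $|z|$, and its integral vanishes. By dominated convergence $I$ is negligible, and the theorem follows from \eqref{twoterms}.
\end{proof}

\section{The large genus limit}
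\subsection{Expansion of the bad set}
Let $\cK$ be the set of $\Mob(\Del^*)$-invariant probability measures $m$ on $\Sigma_0$. If $c<0$, we impose the additional condition
\[
\int\log\frac\pi A\,dm\leq L,\qquad L=\frac{8\pi(2C_0+1)}{|c|}.
\]
The function $\log(\pi/A)$ is lower semicontinuous, so $\cK$ is compact in the weak topology. Let $\cK_0\subset\cK$ be the set of those measures that satisfy the Ward identities.

\begin{proposition}\label{expansion}
Let $\cN$ be an open set of probability measures on $\Sigma_0$ that contains $\cK_0$. There is $\delta_0\in(0,1)$ such that for every $R$, for all sufficiently large $j$ and all $r\in[1,R]$,
\[
\MMM\bigl(\{Y\in B(r):\nu_Y\notin\cN\}\bigr)\leq e^{-\delta_0|X|}\,\MMM(B(r+1)).
\]
\end{proposition}
\begin{proof}
If $c=0$, then $\nu_Y$ always lies in $\cK$. If $c<0$ and $\nu_Y\notin\cK$, then $\SSS(Y)>3L|X|$ by Lemma \ref{lowerS}. By Lemma \ref{density} and Proposition \ref{partition}, for large $j$ the set of such $Y\in B(R)$ has measure at most
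\[
\exp\Bigl(\Bigl(C_0-\frac{|c|L}{8\pi}\Bigr)|X|\Bigr)\leq e^{-|X|}\MMM(B(1)).
\]

Every measure in the compact set $\cK\setminus\cN$ violates \eqref{ward} for some $n\geq2$ and some $P$. Multiplying $P$ by a complex constant, we can cover $\cK\setminus\cN$ by finitely many sets of the form
\[
\Bigl\{m:\int\Lambda\,dm>3\Bigr\},\qquad\Lambda=2\re(D_nP+as_nP).
\]
This cover does not depend on $R$ or $j$. Fix one of its members, and let $O$ be the set of $Y\in B(r)$ with $\int\Lambda\,d\nu_Y>3$.

Let $W$ be the corresponding field \eqref{field}. By Lemma \ref{speed} it has bounded Teichm\"uller length, so its flow is complete. By the same lemma there is $\tau>0$, depending only on $P$, $n$ and $c$, such that up to time $\tau$ the trajectories starting in $O$ stay in $B(r+1)$ and satisfy $\int\Lambda\,d\nu_Y\geq2$. By Theorem \ref{divergence}, $\dv_\MMM W\geq|X|$ along these trajectories when $j$ is large. The time $\tau$ map is a diffeomorphism, and so
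\[
e^{\tau|X|}\,\MMM(O)\leq\MMM(B(r+1)).
\]
Summing over the finite cover and using $|X|\to\infty$ completes the proof.
\end{proof}

\subsection{The main theorems}
\begin{theorem}\label{mainA}
Let $c\leq0$ and $\kappa$ be related by \eqref{ckappa}, and let $X_j$ be an admissible sequence. Let $\mathbf{P}_{j,r}$ be the probability measure on the Teichm\"uller ball $B(r)$ in the Bers slice of $X_j$ that is proportional to
\[
\exp\Bigl(-\frac{26-c}{24\pi}\,\SSS\Bigr)\vol .
\]
The measure $\tilde\nu_\kappa$ is finite, and for every weak neighbourhood $\cN$ of its normalization $\nu_\kappa$ there are $\delta>0$ and $C<\infty$ with the following property. For every $R$ and all sufficiently large $j$, the inequality
\[
\mathbf{P}_{j,r}(\nu_Y\notin\cN)\leq e^{-\delta|X_j|}
\]
holds for all $r\in[1,R]$ outside a set of length at most $C$.
\end{theorem}
\begin{proof}
Put $f_j(r)=|X_j|^{-1}\log\MMM(B(r))$. This function is non-decreasing, and by \eqref{free} it satisfies $|f_j|\leq C_0$ on $[1,R+1]$ for large $j$.

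Suppose that $\cK_0$ is empty. Proposition \ref{expansion} with $\cN=\emptyset$ then gives $f_j(r+1)\geq f_j(r)+\delta_0$ for all $r\in[1,R]$. This is impossible when $R$ is large. So $\cK_0$ is not empty. By Corollary \ref{identify}, $\tilde\nu_\kappa$ is finite and $\cK_0=\{\nu_\kappa\}$.

We may assume that $\cN$ is open. Let $\delta_0$ be given by Proposition \ref{expansion}, so that
\[
\mathbf{P}_{j,r}(\nu_Y\notin\cN)\leq\exp\bigl((f_j(r+1)-f_j(r)-\delta_0)|X_j|\bigr).
\]
Since $\int_1^R(f_j(r+1)-f_j(r))\,dr\leq2C_0$, the non-negative integrand exceeds $\delta_0/2$ only on a set of length at most $4C_0/\delta_0$. The theorem follows with $\delta=\delta_0/2$.
\end{proof}

\begin{theorem}\label{mainB}
Under the same assumptions, let $\mathbf{Q}_{j,\vep}$ be the probability measure on the whole Bers slice of $X_j$ that is proportional to
\[
\exp\Bigl(\frac{c}{24\pi}\,\SSS-\vep|X_j|d\Bigr)\lambda .
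\]
For every weak neighbourhood $\cN$ of $\nu_\kappa$ there is $\delta>0$ such that for every $\vep\in(0,\delta)$ and all sufficiently large $j$,
\[
\mathbf{Q}_{j,\vep}(\nu_Y\notin\cN)\leq e^{-\delta|X_j|}.
\]
\end{theorem}
\begin{proof}
Let $\delta_0$ be given by Proposition \ref{expansion}, and put $\delta=\delta_0/4$. Write $\MMM'=e^{c\SSS/24\pi}\lambda$ and $\mathcal{Z}=\int e^{-\vep|X|d}\,d\MMM'$. By \eqref{lebesgue}, $\MMM'(T)\leq e^{C_0|X|}$ and $\mathcal{Z}\geq e^{-C_0|X|}$. Hence, for an integer $R\geq(2C_0+1)/\vep$, the complement of $B(R)$ has probability at most $e^{-|X|}$.

On $B(R+1)$ we have $\MMM'=e^{o(|X|)}\MMM$ by Lemma \ref{density}. Let $1\leq k\leq R$. By Proposition \ref{expansion}, the contribution to $\mathcal{Z}$ of the points with $k-1\leq d\leq k$ and $\nu_Y\notin\cN$ is at most
\[
e^{-\vep(k-1)|X|}\,e^{-\delta_0|X|+o(|X|)}\,\MMM'(B(k+1))\leq e^{(2\vep-\delta_0+o(1))|X|}\mathcal{Z}.
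\]
Summing over $k$ and using $2\vep<\delta_0/2$, we obtain the assertion.
\end{proof}

\begin{corollary}
There are sequences $r_j\to\infty$ and $\vep_j\to0$ such that, for $Y$ chosen according to $\mathbf{P}_{j,r_j}$ or $\mathbf{Q}_{j,\vep_j}$, the following statements hold.
\begin{itemize}
\item[(i)] The measures $\nu_Y$ converge to $\nu_\kappa$ in probability.
\item[(ii)] For a uniformly chosen frame $y$, the domain $g_y(\Del^*)$ converges in law, in the Carath\'eodory topology, to the exterior of the normalized SLE$_\kappa$ loop.
\item[(iii)] In probability,
\[
\frac1{|X_j|}\iint_Y|\vartheta|^2\rho^{-1}\longrightarrow\frac{9}{2(26-c)} .
\]
\end{itemize}
\end{corollary}
\begin{proof}
Part (i) follows from the two theorems by a diagonal argument, and (ii) follows from (i) by averaging. The left-hand side in (iii) equals $\frac94\int|b_1|^2d\nu_Y$, because $s_2=-6b_1$. The identity \eqref{ward} with $n=2$ and $P=\bar b_1$ gives $\int|b_1|^2d\nu_\kappa=2/(26-c)$.
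\end{proof}

\begin{remark}
In terms of the renormalized volume $V_R=\SSS/4$, the density in \eqref{gibbs} is $\exp(-V_R/4\pi G)$ with $3/(2G)=26-c$. It is thus the weight of three-dimensional gravity with Newton constant $G$, and the Brown-Henneaux central charge \cite{BH} is the Liouville central charge $26-c$ that accompanies SLE$_\kappa$.
\end{remark}

\begin{remark}
Admissibility is typical. By Mirzakhani's results \cite{Mir}, a Weil-Petersson random surface of large genus has systole at least $s$ with probability $1-O(s^2)$, and with high probability its injectivity radius is large on most of its area.
\end{remark}

\begin{remark}
Three questions remain open. The first is whether one can take $\vep=0$ in Theorem \ref{mainB} before passing to the limit; our estimate of $Z_\Gamma$ uses a bound on $d$. The second is whether the component $\Omega$ converges jointly with $\Omega^*$. The third is the range $0<c\leq1$. Theorem \ref{divergence} holds for every $c$, but the upper bound in \eqref{free} was obtained from $c\SSS\leq0$.
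\end{remark}

\end{document}
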